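# The sharp exponent in Krylov's parabolic maximum principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the parabolic form of Pucci's problem in every dimension. For uniformly parabolic operators with measurable coefficients, normalized as Pucci normalized elliptic ones, we determine exactly for which $q$ the maximum principle holds with right-hand side in $L^q$. We also prove a Lorentz endpoint estimate. For the class $I\le a\le KI$ we find the exact exponent in one space dimension, and its sharp asymptotics as $K\to\infty$ in all dimensions.

## 1. Introduction

Let $n\ge1$ and $N=n+1$. Let $\mathcal B$ be the space of symmetric $N\times N$ matrices with diagonal blocks of sizes $1$ and $n$ and no other entries. Put
$$Hu=\operatorname{diag}(u_t,D_x^2u),\qquad Lu=\operatorname{tr}(\mathbf a\,Hu)=a^0u_t+a^{ij}u_{ij}.$$
The coefficient $\mathbf a(t,x)=\operatorname{diag}(a^0,a)$ is measurable, with values in a compact convex set $\mathcal A\subset\mathcal B$ of positive definite matrices. For a bounded cylinder $Q=(0,T)\times\Omega$, let $\partial'Q=\partial Q\setminus(\{0\}\times\Omega)$.

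We say that $(\mathrm K_q)$ *holds for* $\mathcal A$ if, for every such $Q$, there is $C=C(\mathcal A,q,Q)$ with
$$\sup_Qu\le\sup_{\partial'Q}u+C\|(Lu)_-\|_{L^q(Q)}\tag{1}$$
for all these $L$ and all $u\in W^{1,2}_{q,\rm loc}(Q)\cap C(\overline Q)$.

### Previous results

For elliptic operators with $\operatorname{tr}a=1$ and $a\ge\alpha I$, Pucci [17] conjectured the optimal exponent in 1966, on the basis of radial examples. Astala, Iwaniec and Martin [1] proved the planar case, and Kuo and Trudinger [14] the case of integer exponents; see also [19]. The full conjecture was recently proved by Chen, Trudinger and Wang [6] and by Hung and Wu [11]. The paper [6] also treats elliptic operators with a bounded eigenvalue ratio.

For parabolic operators, Krylov [12] proved $(\mathrm K_{n+1})$; see also Tso [20]. The reverse Hölder method of Fabes and Stroock [8] gives $(\mathrm K_q)$ for some $q<n+1$ depending on the ellipticity [5, 7]. To my knowledge, the optimal exponent as a function of the ellipticity was unknown even for $n=1$.

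### New results

The parabolic version of Pucci's class is
$$\mathcal P_\alpha=\{\mathbf a\in\mathcal B:\ \operatorname{tr}\mathbf a=1,\ \mathbf a\ge\alpha I\},\qquad 0<\alpha<1/N.$$
Every uniformly parabolic operator belongs to such a class after division by its trace. Write $\|f\|_{q,1}=\int_0^\infty|\{|f|>\lambda\}|^{1/q}d\lambda$ for the Lorentz norm.

**Theorem 1.** *Let*
$$p=(n+1)(1-n\alpha),\qquad p_*=\max\Big\{p,\frac{n+2}2\Big\}.$$
*Then $(\mathrm K_q)$ holds for $\mathcal P_\alpha$ if and only if $q>p_*$. If $p\ne(n+2)/2$ and $q>p_*$, the norm in (1) can be replaced by $\|(Lu)_-\|_{p_*,1}$.*

**Theorem 2.** *Let $K>1$ and $\mathcal U_K=\{\operatorname{diag}(1,a):I\le a\le KI\}$.*

*(a) For $n=1$, $(\mathrm K_q)$ holds for $\mathcal U_K$ if and only if*
$$q>\max\Big\{\frac32,\ \frac{2\sqrt K}{\sqrt K+1}\Big\}.$$

*(b) For fixed $n$, the infimum of the exponents for which $(\mathrm K_q)$ holds is*
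$$n+1-\frac{2n+o(1)}{\sqrt K}\qquad(K\to\infty).$$
*Whenever $\sqrt K>n-1$, the estimate fails at $q=n+1-2n/(\sqrt K+1)$.*

The positive results also hold as occupation-time estimates for non-Markovian martingales (see the end of Section 4). I do not determine the exact exponent for $\mathcal U_K$ at finite $K$ when $n\ge2$.

### Method

Backhoff-Veraguas and Beiglböck [2] study martingales that pay the specific relative entropy $\theta-\log\theta-1$ for running at speed $\theta$, and they optimize over time changes. Their value function at time zero solves an equation of the form $1+v''=fe^{2v}$. We use an equation of similar form to construct barriers. Let
$$M(A)=\min_{\mathbf a\in\mathcal A}\operatorname{tr}(\mathbf aA).$$
For trace-one coefficients, a controller who may change time at this price has the Bellman equation
$$\gamma v+\log f=\min_{\theta>0,\ \mathbf a\in\mathcal A}\{\theta\operatorname{tr}(\mathbf aHv)+\theta-\log\theta-1\},$$
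that is,
$$M(I+Hv)=fe^{\gamma v}.\tag{2}$$
The logarithmic cost gives semiconcavity without any use of uniform ellipticity. We can therefore add a degenerate cone constraint to (2). On that cone we prove an integral inequality of non-integer degree, which controls the size of the barrier.

That inequality comes from a parabolic Morse inequality (Lemma 5). Its elliptic antecedents are the truncated determinants of Šverák [18], their use by Faraco and Zhong [9], and Guerra's use of Morse theory [10]. Integration over scales follows [3], and the semiconcavity argument follows [4]. Symmetric functions of fractional order also occur in the recent elliptic literature [16]. I claim no priority for that notion and prove what is needed.

## 2. Symmetric functions of non-integer order

For a symmetric matrix with eigenvalues $\mu_1\ge\dots\ge\mu_N$, let $\sigma_i$ be the elementary symmetric functions. Put
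$$E_i=\sigma_i\Big/\binom Ni,\qquad P(\lambda)=\prod_i(\lambda-\mu_i).$$
We use Newton's inequalities $E_i^2\ge E_{i-1}E_{i+1}$ and these standard facts about the Gårding cone $\Gamma_k=\{E_1,\dots,E_k>0\}$:

- It is open, convex, and stable under adding positive semidefinite matrices.
- $\mu_k>0$ on $\Gamma_k$, and $E_k=0$ on $\partial\Gamma_k$.
- $\mu_{N-1}+\mu_N>0$ on $\Gamma_{N-1}$.

Let $p=k+s$, with $1\le k\le N-1$ and $0<s<1$. For $\lambda>0$ define
$$\Phi(\lambda)=\kappa\sum_{i=0}^N(-1)^{k+i}\frac{\sigma_i\lambda^{p-i}}{p-i},\qquad \kappa=\frac1{N!}\prod_{i=0}^N|p-i|.$$
When $\mu_k>0$, set $F_p=\Phi(\mu_k)$. This function is homogeneous of degree $p$. Since $\Phi'(\lambda)=\kappa(-1)^k\lambda^{p-N-1}P(\lambda)$,
$$\Phi(\lambda)\le F_p\quad\text{for positive }\lambda\in[\mu_{k+1},\mu_{k-1}],\tag{3}$$
where $\mu_0=\infty$.

By Lagrange's formula, $\Phi(\lambda)=\lambda^pR(p)$, where $R$ is the polynomial of degree at most $N$ with $R(i)=E_i\lambda^{-i}$ for $i=0,\dots,N$. The $N$-th difference of these values is $\pm\lambda^{-N}P(\lambda)$. Hence:

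$(*)$ *For $\lambda=\mu_k$ we have $\deg R\le N-1$, so any one interpolation node may be dropped.*

On $\Gamma_k$ define, for $0\le s<1$,
$$D=\sqrt{E_k^2-E_{k-1}E_{k+1}},\qquad r=\frac{E_k+D}{E_{k-1}},\qquad G_s=r^s(E_k-sD).$$

**Lemma 3.** *On $\Gamma_k$ we have $r\le\mu_1$, and $F_{k+s}\le G_s$ for $0<s<1$.*

*Proof.* We use induction on $N$. If $N=2$, then $k=1$ and $r=\mu_1$. By $(*)$, $R$ is affine, so
$$F_p=\mu_1^s\big(E_1+s(E_1-\mu_1)\big)=G_s.$$
Let $N\ge3$. By continuity, assume that the $\mu_i$ are distinct and nonzero.

Suppose $k\le N-2$, and let $\nu\in\mathbb R^{N-1}$ be the roots of $P'$. Then $E_i(\nu)=E_i(\mu)$ for $i<N$. Also $\nu_k\le\mu_k\le\nu_{k-1}$ and $\nu_1\le\mu_1$. Dropping the node $N$ and using (3),
$$F_p(\mu)=\Phi_\nu(\mu_k)\le F_p(\nu).$$
The quantities $r$ and $G_s$ are unchanged, so the induction hypothesis applies.

Suppose $k=N-1$, and let $\nu$ be the $N-1$ roots of
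$$NP-\lambda P'=-P(\lambda)\sum_i\frac{\mu_i}{\lambda-\mu_i}.$$
Comparing coefficients gives $E_i(\nu)=E_{i+1}(\mu)/E_1(\mu)$. There is a root in each interval $(\mu_{i+1},\mu_i)$ with $i<k$. The last root lies in $(\mu_N,\mu_k)$ if $\mu_N>0$. If $\mu_N<0$, it lies in $(-\infty,\mu_N)$, because $\sigma_1>0$.

Thus $\nu\in\Gamma_{k-1}$, $\nu_k<\mu_k<\nu_{k-1}$ and $\nu_1\le\mu_1$. Dropping the node $0$ and using (3),
$$F_p(\mu)\le E_1(\mu)F_{p-1}(\nu).$$
With $k-1$ in place of $k$ for $\nu$, the quantity $r$ is unchanged and $G_s(\mu)=E_1(\mu)G_s(\nu)$. The induction hypothesis applies again. ∎

In particular $|G_s|\le\mu_1^{1+s}E_{k-1}$. So $G_s$ extends continuously to $\overline\Gamma_k$, with value $0$ where $E_{k-1}=0$. The extension is nonpositive on $\partial\Gamma_k$.

**Lemma 4.** *Let $p=k+s$ with $0\le s<1$, and let $\bar\mu$ be the mean of $\mu_1,\dots,\mu_{N-1}$. Suppose that $0\ne\mu\in\overline\Gamma_k$ and*
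$$p\mu_N+(N-p)\bar\mu\le0.$$
*Then $G_s\le0$, and $G_{s'}<0$ for every $s'\in(s,1)$.*

*Proof.* The hypotheses force $\mu_N=-b<0$. Let $e_i$ be the normalized symmetric functions of the other $N-1$ eigenvalues. Then
$$NE_i=(N-i)e_i-ibe_{i-1}.$$
Since $E_1,\dots,E_k\ge0$, induction gives $e_1,\dots,e_k>0$. Put
$$\rho=e_k/e_{k-1},\qquad U=(N-k)\rho-kb,\qquad V=\rho+b.$$
Newton's inequalities give $\rho\le\bar\mu$, $e_{k+1}\le\rho e_k$ and $e_{k-2}\le e_{k-1}/\rho$. (An index out of range occurs below only with coefficient zero.) Therefore
$$NE_k=e_{k-1}U,\qquad NE_{k+1}\le e_{k-1}\rho(U-V),\qquad NE_{k-1}\ge e_{k-1}\frac{U+V}\rho.$$
Moreover $U-sV=(N-p)\rho-pb\le0$, so $0\le U\le sV<V$. It follows that $E_{k-1}>0$ and $ND\ge e_{k-1}V>0$. Hence $r>0$ and $E_k\le sD$. ∎

## 3. A parabolic Morse inequality

Periodic functions live on $\mathbb T^N=\mathbb R^N/\mathbb Z^N$, and unlabelled integrals are over $\mathbb T^N$. Let $\operatorname{ind}A$ be the number of negative eigenvalues of $A$. The function
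$$J_j(A)=(-1)^j\det A\cdot\mathbf 1_{\{\operatorname{ind}A\le j\}}$$
is continuous.

**Lemma 5.** *Let $v\in W^{1,2}_\infty(\mathbb T^N)$ and let $B=\operatorname{diag}(b,B')\in\mathcal B$ be invertible. Then $\int\det(B+Hv)=\det B$.*

*Let $1\le j\le n$. Suppose that either $B>0$, or $b<0$ and $\operatorname{ind}B'\ge j$. Then*
$$\int J_j(B+Hv)\ge J_j(B).$$

*Proof.* By mollification assume that $v$ is smooth. For $(\xi,y)\in\mathbb R\times\mathbb R^n$ put
$$g_t(x)=b(t-\xi)+\tfrac12B'(x-y)\cdot(x-y)+v(t,x).$$
Call $(t,x)$ an *event* if $g_t(x)=0$ and $\nabla g_t(x)=0$. Equivalently, $(\xi,y)=\Theta(t,x)$, where
$$y=x+B'^{-1}\nabla v,\qquad \xi=t+b^{-1}\big(v+\tfrac12B'^{-1}\nabla v\cdot\nabla v\big).$$
The map $\Theta$ is the identity plus a periodic map, so it has degree one on $\mathbb T^N$. Since $b\,d\xi=(b+v_t)\,dt+\nabla v\cdot dy$, its Jacobian is $\det(B+Hv)/\det B$. This proves the first assertion.

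Let $\mathcal N_m(\xi,y)$ count the events at which $\operatorname{ind}(B+Hv)=m$. By the area formula, it suffices to prove, for almost every $(\xi,y)$, that
$$\sum_{m\le j}(-1)^{j-m}\mathcal N_m\ \ge\ \begin{cases}(-1)^j&\text{if }B>0,\\0&\text{in the second case.}\end{cases}\tag{4}$$

*Genericity.* By Sard's theorem we may assume that there are finitely many events and that $B+Hv$ is invertible at each. We may also assume that they occur at distinct times. Indeed, if $x_1\neq x_2$ are nondegenerate critical points of $g_t$, the difference of their critical values has $y$-gradient $B'(x_2-x_1)\ne0$. Coincidences therefore occur on countably many hypersurfaces in $(t,y)$, which give a null set of parameters $(\xi,y)$.

*Betti numbers.* We have $|\nabla g_t|\to\infty$ as $|x|\to\infty$, uniformly in $t$, so Morse theory applies. Let
$$\beta_i(t,c)=\dim H_i\big(\{g_t\le c\},\{g_t\le-\ell\};\mathbb Q\big),$$
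where $-\ell$ lies below $c$ and below all critical values. These numbers are locally constant in $(t,c)$ wherever $c$ is a regular value. To see this, use the flow of $-\partial_tg\,\nabla g/|\nabla g|^2$, cut off near the two levels.

If $c$ is below all critical values, every $\beta_i$ vanishes. If $c$ is above all critical values, $\beta_i=1$ for $i=\operatorname{ind}B'$ and the others vanish. This holds because $v$ is bounded, so the low sublevel sets of $g_t$ interleave with those of the quadratic form.

*Counting.* Let $t$ decrease from $+\infty$ to $-\infty$, and follow
$$\chi(t)=\sum_{i<j}(-1)^{j-i}\beta_i(t,0).$$
Its total change is the right side of (4).

Consider an event with spatial index $i$. The corresponding critical value crosses zero with time derivative $b+v_t\ne0$. If this derivative is positive, an $i$-cell is attached and $m=i$. If it is negative, an $i$-cell is removed and $m=i+1$.

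Attaching an $i$-cell either raises $\beta_i$ by one or lowers $\beta_{i-1}$ by one. It changes $\chi$ by $(-1)^{j-i}$ if $i<j$, by $0$ or $1$ if $i=j$, and by $0$ if $i>j$. Removal has the opposite effect. In every case the change is at most $(-1)^{j-m}\mathbf 1_{\{m\le j\}}$. Summing over the events gives (4). ∎

**Lemma 6.** *Let $p=k+s$ with $0<s<1$, and let $j=N-k$. Let $\Xi=\operatorname{diag}(1,\Xi')$, where $0<\Xi'\le I$ has the eigenvalue $1$ with multiplicity at least $j$. Suppose that $c>0$, $v\in W^{1,2}_\infty(\mathbb T^N)$, and $A=cI+Hv$ satisfies $\operatorname{ess\,inf}\mu_k(A)>0$. Then*
$$\int F_p(\Xi^{-1/2}A\,\Xi^{-1/2})\ge c^pF_p(\Xi^{-1}).$$

*Proof.* Write $\tilde A=\Xi^{-1/2}A\Xi^{-1/2}$, and note that $\mu_k(\tilde A)\ge\mu_k(A)$. For all but finitely many $\lambda>0$, Lemma 5 applies to $B=cI-\lambda\Xi$. It gives
$$\int J_j(\tilde A-\lambda I)\ge J_j(c\Xi^{-1}-\lambda I),\qquad \int\sigma_i(\tilde A)=\sigma_i(c\Xi^{-1}).$$
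For any symmetric $X$ we have $J_j(X-\lambda I)=(-1)^kP(\lambda)\mathbf 1_{\{\lambda<\mu_k\}}$. If $\mu_k>0$, splitting the following integral at $\mu_k$ shows that
$$F_p(X)=\kappa\int_0^\infty\Big[J_j(X-\lambda I)-\sum_{i>k}(-1)^{k+i}\sigma_i(X)\lambda^{N-i}\Big]\lambda^{p-N-1}d\lambda.$$
The convergence is absolute, and uniform for bounded $X$ with $\mu_k$ bounded away from zero. Apply Fubini's theorem. ∎

## 4. Barriers

The function $M$ is concave, monotone and positively homogeneous, hence superadditive.

A *certificate of order $p$* for $\mathcal A$ is a continuous function $W$ on $\overline\Gamma_k\cap\mathcal B$, for some $k$, with the following properties.

- **(C1)** There is $c_0>0$ such that $\int W(c(I+Hv))\ge c_0c^p$ whenever $c>0$, $v\in W^{1,2}_\infty(\mathbb T^N)$ and $I+Hv\in\overline\Gamma_k$ a.e.
- **(C2)** $W\le0$ on $\partial\Gamma_k$.
- **(C3)** The quantity $\omega(\varepsilon)=\sup\{W_+(A):M(A)\le\varepsilon\}$ is finite for $\varepsilon=1$ and tends to $0$ as $\varepsilon\downarrow0$.

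**Proposition 7.** *Suppose that $\mathcal A$ has a certificate of order $p$, and put $d=n+2$. Let $q\ge\max\{p,d/2\}$, excluding the case $q=p=d/2$. Then (1) holds with the norm $\|(Lu)_-\|_{q,1}$ for all $u\in W^{1,2}_{q_1,\rm loc}(Q)\cap C(\overline Q)$, $q_1>q$. In particular, $(\mathrm K_{q_1})$ holds for every $q_1>\max\{p,d/2\}$.*

We use two classical facts.

- **(F1)** For $g\in C_c^\infty(\mathbb R\times\mathbb T^n)$, the uniformly parabolic Bellman equation $M(H\psi)=g$ has a $C^{1,2}$ solution that vanishes at all times later than the support of $g$ [13, Ch. 6].
- **(F2)** A $C^{1,2}$ solution of $L\psi=0$ in a cylinder centred at $0$ satisfies $|\psi(0)|\le C\|\psi\|_{L^1}$, with $C$ depending only on $\mathcal A$ and the cylinder. This is the local maximum principle [15, Ch. VII].

*Proof.* **Step 1: solving (2) with a constraint.** Fix $\gamma>0$ and a smooth periodic $f>0$. Let $\mathcal S$ be the set of smooth periodic $w$ with
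$$I+Hw\in\overline\Gamma_k,\qquad M(I+Hw)\ge fe^{\gamma w}.\tag{5}$$
Very negative constants belong to $\mathcal S$. Evaluating (5) at a maximum point shows that $\mathcal S$ is uniformly bounded above. Let $v=\sup\mathcal S$.

If $w_1,w_2\in\mathcal S$ and $\zeta\in\mathbb R^N$, then
$$\tfrac12\big(w_1(\cdot+\zeta)+w_2(\cdot-\zeta)\big)-\gamma^{-1}\|D^2_{t,x}\log f\|_\infty|\zeta|^2\in\mathcal S.$$
This follows from convexity of the cone, concavity of $M$ and the arithmetic–geometric mean inequality. Thus $v$ is semiconcave in $(t,x)$, and hence Lipschitz.

The set $\mathcal S$ is also closed under the smoothed maximum
$$\tfrac12\big(w_1+w_2+\varrho(w_1-w_2)\big)-2\epsilon,$$
where $\varrho$ is smooth and convex and $\varrho(y)=|y|$ for $|y|\ge\epsilon$. Indeed, $H$ of this function dominates a convex combination of $Hw_1$ and $Hw_2$. The function lies below both $w_i$ where $|w_1-w_2|<\epsilon$, and equals $\max(w_1,w_2)-2\epsilon$ elsewhere.

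By compactness, $v$ is therefore a uniform limit of members of $\mathcal S$. The conditions (5) are families of inequalities that are linear in $Hw$, so they pass to $v$ in the sense of distributions. In particular
$$v_t+\Delta v\ge-N.\tag{6}$$
Together with semiconcavity, this gives $v\in W^{1,2}_\infty$. So $v$ satisfies (5) a.e.

We claim that, almost everywhere,
$$I+Hv\in\partial\Gamma_k\quad\text{or}\quad M(I+Hv)=fe^{\gamma v}.\tag{7}$$
Otherwise, by Aleksandrov's theorem, both conditions in (5) are strict at a point $z_0$ where $v$ has a second-order Taylor polynomial $\Pi$. Choose first $\eta$ and then $\rho$ small. The function
$$\Pi(z)+\eta\big(\rho^2/4-|z-z_0|^2\big)$$
satisfies (5) in $B_\rho(z_0)$. It exceeds $v$ at $z_0$ and is strictly below $v$ near $\partial B_\rho(z_0)$. Glue it, by a smoothed maximum, to a member of $\mathcal S$ sufficiently close to $v$. The result is a member of $\mathcal S$ that exceeds $v$ at $z_0$, a contradiction.

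Let $P_\sigma$ be the heat semigroup on $\mathbb T^n$. By (6),
$$v(t,x)\le P_\sigma v(t+\sigma,\cdot)(x)+N\sigma.$$
Apply this at a maximum point and average over $\sigma\in[1,2]$, where the heat kernel is bounded below. We obtain
$$\|v-\max v\|_{L^1}\le C(n).\tag{8}$$

**Step 2: a barrier that is small in mean.** Let $S\subset\mathbb T^N$ be compact and let $\eta>0$. Choose $\varepsilon\in(0,1)$ with $\omega(\varepsilon)\le\eta$. Choose a smooth $f$ with $\varepsilon\le f\le1$, equal to $1$ near $S$, and equal to $\varepsilon$ outside a set of measure at most $|S|+\eta$.

Let $v$ be as in Step 1, and put $c=e^{-\gamma\max v}$. By (7), almost everywhere $c(I+Hv)$ either lies in $\partial\Gamma_k$ or satisfies $M\le f$. Hence (C1)–(C3) give, for every $\gamma$,
$$c_0c^p\le\omega(1)(|S|+\eta)+\eta.$$

Let $w=(v-\max v)*\varphi$, where the mollifier $\varphi$ is chosen so that $f=1$ on $S-\operatorname{supp}\varphi$. By (8), $-C\|\varphi\|_\infty\le w\le0$, uniformly in $\gamma$. Jensen's inequality gives $M(I+Hw)\ge0$ everywhere, and $M(I+Hw)\ge c^{-1}e^{\gamma w}$ on $S$. Take $\gamma$ so small that $e^{\gamma w}\ge1/2$.

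Choose $C_1$ with $C_1a^0\ge\operatorname{tr}\mathbf a$ on $\mathcal A$, and put $\phi=2c\,(w+C_1(t-1))$. Then
$$M(H\phi)\ge\mathbf 1_S,\qquad \phi\le0\ \text{ for }t\le1,\qquad \|\phi\|_{L^1((-1,1)\times\mathbb T^n)}\le C(|S|+\eta)^{1/p}.\tag{9}$$

**Step 3: a barrier that is small at a point.** Put $\|z\|=\max\{|t|^{1/2},|x|\}$. Call $\psi\in C^{1,2}(\mathbb R^N)$ a *barrier for $S$* if $\psi\le0$ and $M(H\psi)\ge\mathbf 1_S$.

First let $S\subset\{1/8\le\|z\|\le1/4\}$ be compact. Choose a smooth $g$ with $\mathbf 1_S\le g\le1$, whose support $S'$ lies in $\{1/10<\|z\|<1/3\}$ and has measure at most $|S|+\eta$. Extend $g$ periodically in $x$.

Let $\psi$ be given by (F1), and let $\phi$ be given by (9) for $S'$. The comparison principle gives $\phi\le\psi\le0$ for $t\le1$. In $\{\|z\|<1/10\}$, the function $\psi$ solves $L\psi=0$ for a measurable minimizing choice of $\mathbf a$. By (F2), $\psi$ is a barrier for $S$ with
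$$|\psi(0)|\le C(|S|+2\eta)^{1/p}.$$

Now let $S\subset\{\|z\|\le R\}$ be any compact set. Split it into finitely many dyadic shells and a central part in $\{\|z\|\le\rho_0\}$. On the shells, use the preceding barriers, rescaled parabolically. For the central part there is a barrier depending only on $t$, with $|\psi(0)|\le C\rho_0^2$.

Add these barriers. Up to an arbitrarily small error, the sum satisfies
$$|\psi(0)|\le C\sum_{\rho=R,\,R/2,\,R/4,\dots}\rho^2\min\{1,|S|\rho^{-d}\}^{1/p}\le C(R,q)\,|S|^{1/q}.\tag{10}$$
For the last inequality, the sum is $O(|S|^{1/p})$ if $p>d/2$ and $O(|S|^{2/d})$ if $p<d/2$. If $p=d/2$, it loses only a logarithm.

**Step 4: verification.** Let $u$ be smooth on $\overline Q$ and let $z_0\in Q$. Put $g=M(-Hu)_+$, so that $g\le(Lu)_-$. For every integer $l_0$,
$$g<2^{l_0}+\sum_{l\ge l_0}2^l\mathbf 1_{\{g\ge2^l\}}\quad\text{on }\overline Q,$$
and the sum is finite. Combine the barriers (10), centred at $z_0$, with $l_0$ very negative. For each $\eta>0$ we obtain $\psi\le0$ with
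$$M(H\psi)>g\ \text{ on }\overline Q,\qquad|\psi(z_0)|\le C\|g\|_{q,1}+\eta.$$
At a maximum of $u+\psi$ outside $\partial'Q$ we would have $H\psi\le-Hu$, and so $M(H\psi)\le g$. This is impossible. Therefore
$$u(z_0)\le\sup_{\partial'Q}u+|\psi(z_0)|.$$
For general $u$, mollify on compact subcylinders, use $L^{q_1}\subset L^{q,1}$ there, and exhaust $Q$. ∎

**Martingale form.** Let $Z=(T,X)$ start at $z_0\in Q$. Suppose that $dT=a^0ds$ and that $X$ is a continuous local martingale with $d\langle X\rangle=2a\,ds$, where $\operatorname{diag}(a^0,a)\in\mathcal A$ is progressively measurable. Itô's formula and localization give $\mathbb E\int_0^\infty\mathbf 1_S(Z_s)ds\le|\psi(z_0)|$ for every barrier $\psi$ for $S$. By (10), inner regularity and the layer-cake formula,
$$\mathbb E\int_0^\infty|f(Z_s)|\,ds\le C\|f\|_{q,1}$$
for all Borel $f$ supported in $Q$.

## 5. Two certificates

### 5.1 Pucci's class

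Write $p=N(1-n\alpha)=k+s$ with $0\le s<1$. Since $1<p<N$, we have $1\le k\le n$. For $\mathcal P_\alpha$,
$$M(A)=\alpha\operatorname{tr}A+(1-N\alpha)\mu_N=\frac{p\mu_N+(N-p)\bar\mu}N.$$
Fix $s'\in(s,1)$ and put $W=G_s+G_{s'}$.

For (C1), apply Lemma 6 with $\Xi=I$ to $c(I+Hv)+\eta I$, noting that $F_{k+\sigma}(I)=1$. Use Lemma 3 and let $\eta\downarrow0$. This gives
$$\int G_\sigma(c(I+Hv))\ge c^{k+\sigma}\qquad(0<\sigma<1).$$
For $\sigma=0$ we have $G_0=E_k$, and equality holds by the first assertion of Lemma 5. So (C1) holds. Property (C2) was noted after Lemma 3.

For (C3), we show that the closed set $\{M\le1,\ W\ge0\}$ is bounded. Otherwise, normalizing an unbounded sequence in it gives a matrix $A\in\overline\Gamma_k$ with $|A|=1$, $M(A)\le0$ and $G_{s'}(A)\ge0$. This contradicts Lemma 4. The same lemma gives $W\le0$ on $\{M\le0\}$, so (C3) follows by compactness.

Proposition 7 now proves the positive assertions of Theorem 1.

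### 5.2 The class $\mathcal U_K$

After rescaling time we may take $\mathcal A=\{\operatorname{diag}(\sqrt K,a):I\le a\le KI\}$. For $A=\operatorname{diag}(\tau,A')$,
$$M(A)=\sqrt K\,\tau+\operatorname{tr}A'_+-K\operatorname{tr}A'_-.\tag{11}$$
If $n=1$, division by the trace turns this class into $\mathcal P_\alpha$ with $\alpha=1/(1+\sqrt K)$. So Theorem 2(a) is a case of Theorem 1.

For (b), fix $\theta\in(0,1)$, and then $\epsilon\in(0,1)$ with $(1+2n\epsilon)\theta<1$. Put
$$\delta=\frac{2n\theta}{\sqrt K},\qquad p=N-\delta,\qquad k=n,\qquad\Lambda=\frac{\epsilon^\delta(1-\delta)(2-\delta)}\delta.$$
For all large $K$,
$$\delta<\tfrac12,\qquad\epsilon\Lambda>n,\qquad n\Lambda\ge(1+2n\epsilon)\sqrt K.\tag{12}$$
For $e$ uniformly distributed on the unit sphere of $\mathbb R^n$, define
$$\Xi_e=\operatorname{diag}\big(1,\ \epsilon I+(1-\epsilon)e\otimes e\big),\qquad W(A)=\mathbb E_e\,F_p(\Xi_e^{-1/2}A\,\Xi_e^{-1/2}).$$
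The congruence multiplies each ordered eigenvalue by a factor in $[1,1/\epsilon]$. Since $|\mu_N|\le\mu_n$ on $\overline\Gamma_n$, the formula for $\Phi$ shows that $W$ extends continuously by zero where $\mu_n=0$.

For invertible $X$ with $T=\mu_n(X)>0$, the definition of $F_p$ can be rewritten as
$$F_p(X)=\kappa\det X\Big[\frac{T^{-\delta}}\delta+\int_0^T\big(1-\det(I-\lambda X^{-1})\big)\lambda^{-\delta-1}d\lambda\Big].\tag{13}$$
For $X=\Xi_e^{-1}$ we have $T=1$ and the integrand is nonnegative, so $F_p(\Xi_e^{-1})>0$. Lemma 6 with $j=1$ gives (C1), as in Section 5.1.

Suppose now that $A\in\overline\Gamma_n\cap\mathcal B$ satisfies $W(A)\ge0$ and has a negative eigenvalue $-b$, with unit eigenvector $\nu$. Its other eigenvalues are then positive. Let $X=\Xi_e^{-1/2}A\Xi_e^{-1/2}$, and let $-y$ be the negative eigenvalue of $X^{-1}$. Since $A^{-1}\ge-\nu\otimes\nu/b$,
$$y\le\frac{\Xi_e\nu\cdot\nu}b.$$
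The largest eigenvalue of $X^{-1}$ is $1/T$. Hence, for $0<\lambda<T$,
$$\det(I-\lambda X^{-1})\le(1+\lambda y)(1-\lambda/T)\le1+\lambda y(1-\lambda/T).$$
As $\det X<0$, (13) yields
$$F_p(X)\le\kappa|\det X|\,T^{-\delta}\Big[\frac{yT}{(1-\delta)(2-\delta)}-\frac1\delta\Big].$$
Here $\det X$ does not depend on $e$, and $\mu_n(A)\le T\le\mu_n(A)/\epsilon$. Thus $W(A)\ge0$ implies
$$\mathbb E_e[yT]\ge\Lambda.$$
Together with (12), this has three consequences.

1. Since $yT\le\mu_n/(\epsilon b)$, we get $b<\mu_n/n$. So $\sigma_n(A)=\det A\cdot\operatorname{tr}A^{-1}>0$, and $A\notin\partial\Gamma_n$.
2. If $\tau=-b$, then $y=1/b$ and $T\le A'e\cdot e$. Hence $\sqrt K\,b\le\operatorname{tr}A'/(1+2n\epsilon)$.
3. If $\tau>0$, then $T\le\tau$ and $\mathbb E_ey\le(1+n\epsilon)/(nb)$. Hence $Kb\le\frac{1+n\epsilon}{1+2n\epsilon}\sqrt K\,\tau$.

A positive semidefinite matrix in $\partial\Gamma_n$ has $\mu_n=0$, and so $W=0$ there. With the first consequence, this proves (C2).

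The other two consequences and (11) give $M(A)\ge c|A|$ on $\{W\ge0\}$ for some $c>0$; for $A\ge0$ this is immediate. By homogeneity $W_+\le CM_+^p$, which proves (C3).

Therefore $(\mathrm K_q)$ holds for $q>N-2n\theta/\sqrt K$ once $K$ is large. Since $\theta<1$ was arbitrary, this is the upper bound in Theorem 2(b).

## 6. Sharpness

For constant coefficients, $(\mathrm K_q)$ fails when $q\le(n+2)/2$, because the heat kernel is not locally in $L^{(n+2)/n}$. The remaining counterexamples oscillate alternately in time and in each space variable. Let $I_0,\dots,I_n$ be the diagonal matrix units.

**Lemma 8.** *Let $B=\operatorname{diag}(b_0,\dots,b_n)>0$ and $r_0,\dots,r_n>0$. Suppose that*
$$M\big(B-(b_i/r_i)I_i\big)\le0\quad\text{for every }i,\qquad q:=\sum_ir_i>1.$$
*Then $(\mathrm K_q)$ fails, as does the estimate for every smaller exponent.*

*Proof.* For diagonal $A$ put
$$\mathcal R(A)=\inf_w\int M(A+Hw)_+^q,$$
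where $w$ ranges over smooth periodic functions or, equivalently, over $W^{1,2}_\infty(\mathbb T^N)$. Then $0\le\mathcal R\le M_+^q$, and $\mathcal R$ is homogeneous of degree $q$.

*The function $\mathcal R$ is convex in each diagonal entry.* Let $A=\vartheta A_1+(1-\vartheta)A_2$, where $A_1-A_2$ is a multiple of $I_i$. There is a periodic function $w_0$ of the $i$-th variable alone such that $A+Hw_0$ equals $A_1$ and $A_2$ on slabs of measure $\vartheta$ and $1-\vartheta$. It is piecewise linear if $i=0$, and $C^1$ and piecewise quadratic otherwise.

Take smooth, nearly optimal $w_1,w_2$ for $A_1,A_2$, and smooth cutoffs $0\le\chi_1,\chi_2\le1$ supported in the two slabs. For an integer $l$ put
$$w=w_0+\sum_{m=1}^2\chi_m\,l^{-2}w_m(l^2t,lx).$$
Then
$$Hw=Hw_0+\sum_m\chi_m\,(Hw_m)(l^2t,lx)+O(1/l).$$
Let $l\to\infty$, and then let the cutoffs increase to the indicators of the slabs. This proves the convexity.

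*We have $\mathcal R(B)=0$.* Fix small $\eta,h>0$ and put $r_i'=(1+\eta)r_i$. Let $B_0=B$ and $B_{i+1}=B_i+hb_iI_i$, so that $B_N=(1+h)B$. Then
$$B_i=\vartheta_iB_{i+1}+(1-\vartheta_i)C_i,\qquad C_i=B_i-\frac{b_i}{r_i'}I_i,\qquad\vartheta_i=\frac1{1+r_i'h}.$$
Since $M$ is Lipschitz, the hypothesis gives $\mathcal R(C_i)\le C(\eta+h)^q$. Put $\vartheta=\prod_i\vartheta_i=1-(1+\eta)qh+O(h^2)$. Separate convexity gives
$$\mathcal R(B)\le\vartheta(1+h)^q\mathcal R(B)+(1-\vartheta)C(\eta+h)^q.$$
Letting $h\to0$ yields $\mathcal R(B)\le C(1+\eta)\eta^{q-1}$. Now let $\eta\to0$.

*The counterexample.* Given $\varepsilon>0$, choose a smooth periodic $w$ with $\int M(B+Hw)_+^q<\varepsilon$. On $Q=(0,1)\times(-1,1)^n$ put
$$u=-b_0t-\tfrac12\sum_{i=1}^nb_ix_i^2-l^{-2}w(l^2t,lx).$$
Choose measurable coefficients attaining the minimum in $M(-Hu)$. Then $\|(Lu)_-\|_q^q\le2^n\varepsilon$ for every integer $l$. But as $l\to\infty$,
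$$\sup_Qu-\sup_{\partial'Q}u\longrightarrow\min\{b_0,b_1/2,\dots,b_n/2\}>0.$$
So (1) fails. Smaller exponents follow from Hölder's inequality. ∎

For $\mathcal P_\alpha$, take $B=I$ and $r_i=p/N$. Then $M(I-\frac NpI_i)=0$, so $(\mathrm K_q)$ fails for $q\le p$. This completes Theorem 1 and Theorem 2(a).

For the operator (11), put $\varkappa=\sqrt K>n-1$ and take
$$b_0=\frac{\varkappa+1-n}\varkappa,\quad r_0=\frac{\varkappa+1-n}{\varkappa+1},\qquad b_i=1,\quad r_i=\frac\varkappa{\varkappa+1}\quad(1\le i\le n).$$
Each matrix $B-(b_i/r_i)I_i$ has $M=0$, and
$$\sum_ir_i=n+1-\frac{2n}{\sqrt K+1}>1.$$
This completes Theorem 2(b). ∎
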